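# Kink dynamics in the double sine-Gordon model: asymptotic stability for large perturbations in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study scalar field equations on the line whose vacua have a small positive mass. The class contains the double sine-Gordon equation in an interval of its parameter, as well as polynomial $\phi^8$ models. We show that the kink attracts every solution in its topological sector, up to the energy at which a kink–antikink pair can be created, minus a margin that vanishes with the mass. The perturbation need not be small, symmetric or localized. At any prescribed energy, and for small enough mass, soliton resolution holds whenever the surviving kinks move apart. The proof combines an almost convexity property of the stress-energy tensor, a Liouville theorem of Merle and Zaag with space and time exchanged, and a Virial estimate for perturbations of large energy.

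## 1. Introduction

### 1.1. Main result

We consider the equation
$$
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad W=U+m^2V,\qquad (t,x)\in\mathbb R^2, \tag{1.1}
$$
where $m>0$ is small. The main example is $U=(1-\cos\phi)^2$, $V=1-\cos\phi$. It gives the non-integrable double sine-Gordon equation [CPS],
$$
\partial_t^2\phi-\partial_x^2\phi+(2+m^2)\sin\phi-\sin2\phi=0. \tag{1.2}
$$
A polynomial example is $U=\frac1{64}(1-\phi^2)^4$, $V=\frac1{16}(1-\phi^2)^2(3-\phi^2)$.

In general, we assume that $U\ge0$ and $V$ are smooth and satisfy the following.

- **(A)** At each zero $z$ of $U$, we have $U(z+u)=\frac14u^4+O(u^5)$ and $V(z+u)=\frac12u^2+O(u^4)$.
- **(B)** Either $U$ and $V$ have a common period and $U$ has one zero per period, or $U$ has exactly two zeros and $U\to\infty$, $|V|\lesssim U$ at infinity.

For small $m$ we have $W\ge U/2$. The zeros of $W$, called *vacua*, are those of $U$, and $W''=m^2$ at each of them. Fix consecutive vacua $z_-<z_+$. The *kink* $H=H_m$ is defined by
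$$
H'=\sqrt{2W(H)},\qquad H(0)=\tfrac12(z_-+z_+).
$$
Its energy $M_m=\int (H')^2$ tends to $M_0>0$ as $m\to0$. For $|v|<1$, set $\gamma=(1-v^2)^{-1/2}$ and $H_v(x)=H(\gamma x)$. Then $H_v(x-vt)$ solves (1.1).

By a *solution* we mean a solution with finite energy. Solutions are global and conserve the energy and the momentum
$$
\mathcal E=\int\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi),\qquad \mathcal P=-\int\phi_t\phi_x.
$$
The limits $\phi(t,\pm\infty)$ are vacua and do not depend on $t$.

**Theorem 1.1.** *For every $\delta>0$ there is $m_0>0$ such that the following holds for $0<m\le m_0$ and every solution $\phi$ of (1.1).*

*(i) If $\phi(0,\pm\infty)=z_\pm$ and $\mathcal E\le3M_0-\delta$, there are $v\in(-1,1)$ and a function $y$ with $y(t)/t\to v$ such that, for every bounded interval $I$,*
$$
\|\phi(t,\cdot+y(t))-H_v\|_{L^\infty(\mathbb R)}+\|(\phi_x,\phi_t)(t,\cdot+y(t))-(H_v',-vH_v')\|_{L^2(I)}\to0\quad\text{as }t\to+\infty .
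$$

*(ii) If $\phi(0,\pm\infty)=z$ and $\mathcal E\le2M_0-\delta$, then $\|\phi(t)-z\|_{L^\infty}\to0$.*

Theorem 1.1 is deduced from a result that holds at any energy.

**Theorem 1.2.** *For all $E,\varepsilon>0$ there is $m_0>0$ with the following property. Let $0<m\le m_0$ and let $\phi$ be a solution with $\mathcal E\le E$. There are an integer $N\ge0$, signs $\iota_j$, velocities $v_j\in(-1,1)$ and functions $y_1<\dots<y_N$ with $y_j(t)/t\to v_j$, such that*
$$
r(t,x):=\phi(t,x)-\phi(0,-\infty)-\sum_{j=1}^N\Big[H_{v_j}\big(\iota_j(x-y_j(t))\big)-H(-\iota_j\infty)\Big]
$$
*satisfies the following as $t\to+\infty$.*

*(i) $\limsup\|r(t)\|_{L^\infty}\le\varepsilon$ and $\liminf(y_{j+1}-y_j)\ge1/\varepsilon$.*

*(ii) $r(t,x)\to0$ whenever $t\to\infty$ and $\min_j|x-y_j(t)|\to\infty$.*

*(iii) Suppose that $y_{j+1}-y_j\to\infty$ for all $j$, which is automatic if $N\le1$ or if the $v_j$ are distinct. Then $\|r(t)\|_{L^\infty}\to0$, and near each $y_j(t)$ the solution converges to the corresponding travelling kink in $H^1\times L^2$ on bounded intervals.*

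*Remark 1.1.* The thresholds in Theorem 1.1 are sharp up to $\delta$. The pure multi-kinks of [CJ] give counterexamples with energies arbitrarily close to $3M_m$ and $2M_m$. By conservation of energy, the convergence cannot hold in the global energy norm in general.

*Remark 1.2.* Below these thresholds, Theorem 1.1 excludes breathers and wobbling kinks of any amplitude. It is therefore false for the sine-Gordon equation, which is the limit of (1.2) as $m\to\infty$ after rescaling.

*Remark 1.3.* Three things are not proved here.

- We do not exclude bound states of two or more kinks at mutual distance larger than $1/\varepsilon$. By Theorem 1.2, they are the only possible obstruction to soliton resolution.
- The constant $m_0$ comes from compactness and depends on $\delta$, or on $E$ and $\varepsilon$.
- The $\phi^4$ potential does not satisfy (A). The conjecture of [KMM] on non-odd perturbations of the $\phi^4$ kink is not settled by this paper.

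### 1.2. Discussion of related results

Kowalczyk, Martel and Muñoz [KMM] proved the asymptotic stability of the $\phi^4$ kink under small odd perturbations in the energy space. Their Virial method was extended to moving kinks under a repulsivity condition in [KMMV], and to odd perturbations of other models with internal modes in [KM, CM]. Chen, Li and Yang [CLY] recently treated moving kinks with an internal mode, and they report independent work of Kowalczyk and Martel on several modes. Both [KMMV] and [CLY] contain applications to the double sine-Gordon equation. Dispersive estimates in weighted spaces are obtained in [DM, CL]. All these results concern small perturbations.

Behind them lies the expectation that solutions of any size resolve into kinks and radiation; see [KK] for the conjecture and numerical evidence. For the integrable sine-Gordon equation, where breathers must be added, it is proved for weighted data in [CLL]. For non-integrable models, [JKL, JL] describe the solutions that have the minimal energy needed to contain a given number of kinks. We know of no earlier proof of attraction to the kink from large data for a classical non-integrable model with massive vacua, such as (1.2).

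Several ideas below are borrowed.

- The reduction of asymptotic stability to a Liouville property is due to Martel and Merle [MM].
- The classification of non-radiating solutions from spatial infinity follows Duyckaerts, Kenig and Merle [DKM].
- Convexity as a route to asymptotic velocities comes from $N$-body scattering [De].
- Using $x$ as the evolution variable is classical in the study of breathers [We].
- The proof of Lemma 3.1 is a touching argument of the kind used for viscosity solutions.

The one substantial external result that we use is the Liouville theorem of [MZ], stated in Section 4.2.

## 2. Outline of the proof

1. *Almost convexity.* The stress-energy tensor is the Hessian of a Lipschitz function $\Psi$. Along any segment of length $L$, this function is convex up to an error $O(L^{2/5})$. The error is sublinear by a power, so it can be summed over scales. It follows that every local limit of a solution as $t\to\infty$ is *non-radiating*: all of its energy travels at a single velocity.

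2. *The massless equation.* For $m=0$, a non-radiating solution approaches its vacuum at the rate $1/x$. With $x$ as time, its tail solves a focusing cubic wave equation at the scale-invariant rate. The theorem of [MZ] identifies the tail, and the solution turns out to be static.

3. *Virial type arguments.* For small $m$, a non-radiating solution is therefore uniformly close to a sum of distant kinks. This does not make the problem perturbative. The energy of the remainder may be large, and its amplitude may exceed $m$. If there is at most one kink, we prove a Virial estimate that is uniform in $m$ and shows that the remainder vanishes. Its positivity at the scale $1/m$ comes down to the inequality $\zeta(3)<4/3$.

4. *Convergence.* Every limit profile containing at most one kink is now known, and the theorems follow.

## 3. Preliminaries

From now on $E$ is fixed, all solutions have energy at most $E$, and $m\ge0$ is small. Constants do not depend on $m$ unless they carry the subscript $m$. We write $\Box=\partial_t^2-\partial_x^2$ and $\langle x\rangle=(1+x^2)^{1/2}$.

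### 3.1. The stress potential

Set
$$
e=\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi),\qquad p=-\phi_t\phi_x,\qquad s=e-2W(\phi).
$$
Since $e_t+p_x=0$ and $p_t+s_x=0$, there is a $C^1$ function $\Psi$ with
$$
\Psi_x=\int_{-\infty}^xe,\qquad \Psi_t=-\int_{-\infty}^xp,\qquad \Psi_{tt}=s .
$$
It is convex in $x$, satisfies $|\Psi_t|,|\Psi_x|\le E$, and transforms as a scalar under Lorentz boosts. Its second derivative in the direction $\tau=(1,v)$ is
$$
s_v:=s-2vp+v^2e=\tfrac{(1+v)^2}4(\phi_t+\phi_x)^2+\tfrac{(1-v)^2}4(\phi_t-\phi_x)^2+(v^2-1)W(\phi). \tag{3.1}
$$
For a vacuum $z$ and $u=\phi-z$, the equation gives
$$
u_t^2-u_x^2=\tfrac12\Box(u^2)+uW'(\phi). \tag{3.2}
$$
Hence
$$
s_v=(u_x+vu_t)^2+(1-v^2)\big(\tfrac14\Box(u^2)+G\big),\qquad G=\tfrac12uW'(\phi)-W(\phi). \tag{3.3}
$$

By (A), there is a small $\eta_0>0$ such that $G\ge u^4/8$ for $|u|\le\eta_0$. Since $e\ge|\phi_x|\sqrt{2W(\phi)}$ and $e\geq W(\phi)$, solutions are bounded, and there is $e_0>0$ such that
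$$
|I|\ge1\ \text{ and }\int_Ie\le e_0\quad\Longrightarrow\quad\phi\text{ is within }\eta_0\text{ of a single vacuum on }I. \tag{3.4}
$$

### 3.2. Almost convexity

For $Q\in\mathbb R^2$ and $\tau=(1,v)$, let $q(Q,\ell)=\ell^{-1}\big(\Psi(Q+\ell\tau)-\Psi(Q)\big)$.

**Lemma 3.1.** *For all $Q$, $v$ and $1\le\ell\le L$,*
$$
q(Q,\ell)\le q(Q,L)+C\ell^{-3/5},\qquad q(Q,-\ell)\ge q(Q,-L)-C\ell^{-3/5}.
$$

*Proof.* For $|v|\ge1$, (3.1) gives exact convexity, so let $|v|<1$. Set
$$
g(t,x)=\Psi\big(Q+(t,x+vt)\big),\qquad D=L^{2/5},
$$
and let $l(t)$ be the affine function equal to $g(t,0)$ at $t=0$ and $t=L$. It suffices to prove that $g(t,0)-l(t)\le CD$ on $[0,L]$. This gives the first inequality when $L\le2\ell$, and the general case follows by dyadic summation. The second inequality is symmetric.

Let $g^D$ be the convolution of $g$ with a mollifier supported in $[-D,D]^2$, obtained by scaling the fourth power of a smooth function. Then $|g^D-g|\le CD$. Suppose that $g(t,0)-l(t)\ge AD$ for some $t\in[0,L]$. With $\kappa=e_0/80$, consider
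$$
F(t,x)=g^D(t,x)-l(t)-\frac{AD}{L^2}\,t(L-t)-\frac{\kappa x^2}{D}\qquad\text{on }[0,L]\times\mathbb R .
$$
We have $\sup F\ge\frac34AD-CD$. Since $g$ is Lipschitz, $F\le CD$ for $t\in\{0,L\}$, and $F\to-\infty$ as $|x|\to\infty$. If $A$ is large, $F$ thus has an interior maximum $(t_*,x_*)$, and
$$
g^D_{tt}(t_*,x_*)\le-2AD/L^2=-2AD^{-4}. \tag{3.5}
$$

Comparing $F(t_*,x_*)$ with $F(t_*,x_*\pm h)$ gives
$$
\int(h-|x|)_+\,g^D_{xx}(t_*,x_*+x)\,dx\le2\kappa h^2/D .
$$
Take $h=20D$, and recall that $g_{xx}$ is the energy density. At some time within $D$ of $t_*$, the energy in $|x-x_*|\le9D$ is then at most $e_0$. By finite speed of propagation, the energy in $|x-x_*|\le5D$ is at most $e_0$ for all $|t-t_*|\le D$.

Let $\varpi$ be the mollifier centered at $(t_*,x_*)$, written in the original coordinates. By (3.4), we have $|u|\le\eta_0$ on its support. Then (3.3) gives
$$
g^D_{tt}(t_*,x_*)=\iint\varpi s_v\ge(1-v^2)\iint\Big(\frac{\varpi u^4}8+\frac{u^2\,\Box\varpi}4\Big)\ge-\frac18\iint\frac{(\Box\varpi)^2}{\varpi}\ge-CD^{-4}.
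$$
Together with (3.5), this bounds $A$. ∎

### 3.3. Non-radiating solutions

A solution is *non-radiating with velocity* $v\in(-1,1)$ if $\Psi(t,vt)/t$ has the same limit $c$ as $t\to+\infty$ and as $t\to-\infty$. When $v=0$ we say that it is non-radiating *at rest*.

**Lemma 3.2.** *For such a solution, $c=0$ and $\mathcal P=v\mathcal E$. For all $Q,\ell,t$ and $h>0$,*
$$
|\Psi(Q+\ell\tau)-\Psi(Q)-c\ell|\le C\langle\ell\rangle^{2/5}, \tag{3.6}
$$
$$
\int_{|x-vt|\ge h}e(t)\le\int_{|x|\ge h/2}e(0)+C\langle t\rangle^{2/5}h^{-1}. \tag{3.7}
$$
*Its Lorentz transform with velocity $v$ is non-radiating at rest and has energy $\mathcal E/\gamma$.*

*Proof.* Since $\Psi$ is Lipschitz, $q(Q,L)\to c$ as $L\to\pm\infty$ for every $Q$. Lemma 3.1 and the identity $q(Q,\ell)=q(Q+\ell\tau,-\ell)$ give (3.6). Sending $Q$ to spatial infinity on the left and on the right gives $c=0$ and $\mathcal P=v\mathcal E$.

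Let $\chi$ be smooth with $\mathbf 1_{[-1/2,1/2]}\le\chi\le\mathbf 1_{[-1,1]}$. Then
$$
\int\chi\big(\tfrac xh\big)\big(e(t,x+vt)-e(0,x)\big)dx=h^{-2}\int\chi''\big(\tfrac xh\big)\big(\Psi(t,x+vt)-\Psi(0,x)-ct\big)dx .
$$
With (3.6) and conservation of energy, this gives (3.7). Finally, the boosted solution has energy $\gamma(\mathcal E-v\mathcal P)$, and its potential is the boost of $\Psi$. ∎

Consider solutions $\phi_n$ with parameters $m_n\to m$. In the periodic case, add periods so that $\phi_n(0,0)$ is bounded, and normalize $\Psi_n(0,0)=0$. The energy bound gives equicontinuity. After extraction, $\phi_n\to\phi$ and $\Psi_n\to\Psi_\infty$ locally uniformly, and $\phi$ is a solution with energy at most $E$.

**Lemma 3.3.** *Suppose that $\Psi_\infty$ satisfies (3.6) for some $c$ and some $|v|\le1$. If $|v|=1$, then $\phi$ is a vacuum. If $|v|<1$, then $\phi$ is non-radiating with velocity $v$, and $\nabla_{t,x}\phi_n(t)\to\nabla_{t,x}\phi(t)$ in $L^2_{\rm loc}$ for every $t$.*

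*Proof.* If $|v|=1$, then $\Psi_\infty$ is convex in the direction $\tau$, hence affine in that direction by (3.6). By (3.1) and lower semicontinuity, $\phi_t+v\phi_x=0$. Thus $W'(\phi)=0$, and finite energy forces $\phi$ to be a vacuum.

Let $|v|<1$ and $a_n^\pm=(\partial_t\pm\partial_x)(\phi_n-\phi)$. Then $(\partial_t\mp\partial_x)a_n^\pm\to0$ locally uniformly. After extraction, the measures $(a_n^\pm(t))^2dx$ therefore converge to finite measures $\mu^\pm(t)$ that are transported at velocity $\mp1$. Moreover,
$$
\partial_x^2\Psi_\infty=e+\tfrac14(\mu^++\mu^-).
$$
The total mass of this measure is constant in time, so the proof of (3.7) applies to it. Taking $h=\sqrt t$ and $t\to\infty$ gives $\mu^\pm=0$. The convergence is therefore strong, and $\Psi_\infty$ differs from the potential of $\phi$ by an affine function. ∎

**Lemma 3.4.** *Let $\phi$ be any solution. The limit $\Psi_*(v)=\lim_{t\to+\infty}\Psi(t,vt)/t$ exists, locally uniformly in $v$. If $t_n\to+\infty$ and $x_n/t_n\to v\in[-1,1]$, then the translates $\phi(t_n+\cdot,x_n+\cdot)$ satisfy the hypothesis of Lemma 3.3.*

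*Proof.* The limit exists by Lemma 3.1 with $Q=0$. It is locally uniform because $\Psi$ is Lipschitz.

Fix $Q$ and write $Q_n=(t_n,x_n)+Q=L_n\tau_n$ with $\tau_n=(1,v_n)$, so that $v_n\to v$. In the direction $\tau_n$, both $q(Q_n,L_n)$ and $q(Q_n,-L_n)$ tend to $c:=\Psi_*(v)$. Passing to the limit in Lemma 3.1 gives, for $\ell\ge1$,
$$
\Psi_\infty(Q+\ell\tau)-\Psi_\infty(Q)\le c\ell+C\ell^{2/5},\qquad \Psi_\infty(Q)-\Psi_\infty(Q-\ell\tau)\ge c\ell-C\ell^{2/5}.
$$
Since $Q$ is arbitrary, this is (3.6). ∎

## 4. The massless equation

**Proposition 4.1.** *If $m=0$, every solution that is non-radiating at rest is static. It is thus a vacuum, a kink or an antikink.*

Throughout this section, $\phi$ is such a solution, $z=\phi(0,+\infty)$ and $u=\phi-z$. By (3.7) and (3.4), there is $A$ such that $|u|\le\eta_0$ on
$$
\Omega=\{x\ge A\langle t\rangle^{2/5}\}.
$$

### 4.1. Decay at spatial infinity

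**Lemma 4.2.** *There is $C$ such that for every $B>0$, if $R$ is large enough and $|t_0|\le BR$, then*
$$
f(R):=\int_R^\infty e(t_0,x)\,dx\le CR^{-3},\qquad |u(t_0,R)|\le CR^{-1}.
$$

*Proof.* The second bound follows from the first, since $|u(t_0,R)|^3\lesssim\int_R^\infty u^2|u_x|\lesssim f(R)$.

Let $\delta_0\le1/100$ be a constant to be fixed. Take $R\ge R_0:=A'\langle t_0\rangle^{2/5}$ and $\delta_0R^{-1/2}\le\delta\le\delta_0$. If $A'$ is large in terms of $A$ and $\delta_0$, the region $x\ge R+\delta|t-t_0|$ lies in $\Omega$. We translate time so that $t_0=0$, and set $b(t)=R+\delta|t|$.

**Step 1.** For $1\le\rho\le2$, consider the broken line $x=\rho b(t)$, whose velocity is $v=\rho\delta\operatorname{sign}t$. By (3.7) and $\mathcal P=0$, we have $(\Psi_t,\Psi_x)\to(0,\mathcal E)$ at both ends. Integrating $s_v$ on the two halves gives, for almost every $\rho$,
$$
\lim_{T\to\infty}\int_{-T}^Ts_v\big(t,\rho b(t)\big)\,dt=2\rho\delta f(\rho R),
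$$
and the truncated integrals are uniformly bounded.

Let $\chi$ be the fourth power of a smooth function supported in $[1,2]$, with $\chi\ge1$ on $[\frac54,\frac74]$. Set $\varpi=b^{-1}\chi(x/b)$. Averaging in $\rho$, we obtain
$$
\lim_{T\to\infty}\iint_{|t|\le T}\varpi s_v\lesssim\delta f(R). \tag{4.1}
$$

**Step 2.** We have $(u_t+vu_x)^2-(u_x+vu_t)^2=(1-v^2)(u_t^2-u_x^2)$. Combining this with (3.2) and (3.3), we get for $\lambda=1/32$
$$
s_v=(1-\lambda)(u_x+vu_t)^2+\lambda(u_t+vu_x)^2+(1-v^2)\big[(\tfrac14-\tfrac\lambda2)\Box(u^2)+G-\lambda uW'\big].
$$
Since $uW'\le2u^4$ in $\Omega$, it follows that
$$
s_v\ge ce+\tfrac{15}{64}(1-v^2)\Box(u^2).
$$

Insert this in (4.1). Set $\tilde\varpi=(1-v^2)\varpi$ and integrate the last term by parts, separately for $t>0$ and $t<0$. There are three contributions.

- The terms at $t=\pm T$ are $O(b(T)^{-1/2})$ and vanish in the limit.
- At $t=0$ only the jump of $\partial_t\tilde\varpi$ contributes. It gives at most $C\delta R^{-2}\int_R^{2R}u^2\lesssim\delta f(R)+R^{-3}$.
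- In the interior, $|\Box\tilde\varpi|\,u^2\le\frac c2\varpi e+Cb^{-5}\mathbf 1_{b\le x\le2b}$.

Therefore
$$
\iint\varpi e\lesssim\delta f(R)+\delta^{-1}R^{-3}.
$$
Using only the times $|t|\le R/20$ and finite speed of propagation, we deduce
$$
\int_{1.4R}^{1.6R}e(0)\lesssim\delta f(R)+\delta^{-1}R^{-3}.
$$

**Step 3.** Apply this with $R_j=(8/7)^jR$ and $\delta_j=\delta_0(R/R_j)^{1/2}$, and sum over $j\ge0$:
$$
f(1.4R)\le C\delta_0f(R)+C\delta_0^{-1}R^{-3}.
$$
Fix $\delta_0$ so that $C\delta_0\le1.4^{-6}$. Iteration gives $f(R)\lesssim R^{-3}+(R_0/R)^6$. If $|t_0|\le BR$, then $R_0\le C_BR^{2/5}$, and the last term is $o(R^{-3})$. ∎

### 4.2. Identification of the tail

Let $w$ be continuous on a wedge $\{x\ge R+|t-t_0|\}$. Suppose that $w\to0$ as $x\to\infty$, and that $w_{xx}-w_{tt}=F$ with $|F|\le x^{-2-a}$ for some $a>0$. Integrating over large characteristic rectangles gives
$$
w(t,x)=\frac12\int_x^\infty\!\!\int_{|t'-t|\le x'-x}F\,dt'dx',\qquad\text{hence}\qquad|w|\lesssim x^{-a},\quad|\nabla w|\lesssim x^{-1-a}. \tag{4.2}
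$$

We use the following result. It is the case $p=3$ of [MZ, Theorem 2], with the variables renamed.

**Theorem (Merle–Zaag).** *Let $0<\delta<1$ and let $w$ solve $w_{xx}-w_{tt}=w^3$ in the cone $\{x>\delta|t|\}$. Assume that*
$$
x^{1/2}\|w(\cdot,x)\|+x^{3/2}\|\nabla w(\cdot,x)\|
$$
*is bounded for $x>0$, where the norms are those of $L^2(|t|<x/\delta)$. Then either $w=0$, or*
$$
w=\pm\frac{\sqrt{2(1-d^2)}}{x+c+dt}\qquad\text{with }c\ge0,\ |d|\le\delta .
$$

**Lemma 4.3.** *There is $\sigma\in\{0,1,-1\}$ such that $xu(t,x)\to\sigma\sqrt2$ as $x\to\infty$, uniformly for $|t|\le Bx$, for every $B$.*

*Proof.* Let $\lambda_n\to\infty$. By Lemma 4.2, a subsequence of $\lambda_nu(\lambda_nt,\lambda_nx)$ converges locally uniformly in $\{x>0\}$ to a solution of $w_{xx}-w_{tt}=w^3$ with $|w|\lesssim x^{-1}$. By (4.2), $|\nabla w|\lesssim x^{-2}$. The theorem applies for every $\delta$, so $w=0$ or $w=\pm\sqrt2/(x+c)$ with $c\ge0$.

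Let $a(x)=|xu(0,x)|$. If $a\to0$, all such limits vanish and $\sigma=0$.

Otherwise, choose $\alpha\in(0,\sqrt2)$ with $\alpha<\limsup a$. For large $\lambda$, the inequality $a(\lambda)\ge\alpha$ implies $a(2\lambda)\ge\alpha$. Indeed, every limit $w$ with $|w(0,1)|\ge\alpha$ satisfies $2|w(0,2)|>\alpha$. Hence $a(2^k\lambda)\ge\alpha$ for some $\lambda$ and all $k\ge0$.

Every limit then satisfies $|xw(0,x)|\ge\alpha$ at arbitrarily small $x$. This forces $w=\pm\sqrt2/x$, and the sign is fixed by continuity. ∎

### 4.3. Proof of Proposition 4.1

**Claim 4.4.** *Let $R\ge0$. A continuous solution of $w_{xx}-w_{tt}=6x^{-2}w$ in $\{x>R+|t|\}$ with $|w|\le x^{-1/2}$ has the form $w=(a+bt)x^{-2}$.*

*Proof.* The Darboux transform
$$
f=(\partial_x+x^{-1})(\partial_x+2x^{-1})w=w_{xx}+3x^{-1}w_x
$$
solves the free wave equation in the sense of distributions. Its translates along both null directions tend to $0$, so $f=0$. As $w$ decays in $x$, this gives $w=a(t)x^{-2}$. The equation then gives $a''=0$. ∎

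For $\sigma=\pm1$, let $S$ be a solution of $S'=-\sigma\sqrt{2U(z+S)}$ near $+\infty$ with
$$
S\sim\sigma\sqrt2\,x^{-1},\qquad S'\sim-\sigma\sqrt2\,x^{-2}.
$$
Set $S_{y,v}=S(\gamma(x-y-vt))$. For $\sigma=0$, set $S=0$.

**Claim 4.5.** *There is $\eta>0$ with the following property. If $R\ge1/\eta$ and $|xu-\sigma\sqrt2|\le\eta$ on a wedge $\{x\ge R+|t-t_0|\}$, then $u=S_{y,v}$ on this wedge for some $(y,v)$.*

*Proof.* For $\sigma=0$, (4.2) gives $\sup x|u|\le C\eta^2\sup x|u|$, so $u=0$.

Let $\sigma=\pm1$, and suppose that the claim fails along a sequence $\eta_n\to0$. Translate in time and apply the scaling $u\mapsto R_nu(R_n\,\cdot)$. We obtain functions $u_n$ on $\Sigma=\{x\ge1+|t|\}$ and rescaled families $S^n_{y,v}$ of exact solutions. Put $\|w\|=\sup_\Sigma x^{1/2}|w|$, and let $(y_n,v_n)$ realize
$$
d_n=\min_{|y|,|v|\le1/4}\|u_n-S^n_{y,v}\|>0 .
$$
Then $d_n\to0$ and $(y_n,v_n)\to0$. The function $w_n=(u_n-S^n_{y_n,v_n})/d_n$ has norm $1$ and solves
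$$
(\partial_x^2-\partial_t^2)w_n=P_nw_n,\qquad x^2P_n\to6\ \text{ uniformly on }\Sigma.
$$
By (4.2), $|\nabla w_n|\lesssim x^{-3/2}$. By Claim 4.4, a subsequence converges locally uniformly to $w=(a+bt)x^{-2}$.

The convergence holds in the norm $\|\cdot\|$. Otherwise $x_n^{1/2}|w_n(t_n,x_n)|\ge c>0$ at some points with $x_n\to\infty$. The functions $x_n^{1/2}w_n(x_n\,\cdot)$ would then have a nonzero limit on $\{x>|t|\}$, bounded by $x^{-1/2}$. By Claim 4.4 this limit is $(a'+b't)x^{-2}$, which violates the bound near the origin.

Finally, as $n\to\infty$ and $(y,v)\to0$, we have in the norm $\|\cdot\|$
$$
\partial_yS^n_{y,v}\to\sigma\sqrt2\,x^{-2},\qquad\partial_vS^n_{y,v}\to\sigma\sqrt2\,t\,x^{-2}.
$$
Replacing $(y_n,v_n)$ by $(y_n,v_n)+\sigma d_n(a,b)/\sqrt2$ therefore reduces the distance to $o(d_n)$. This contradicts minimality. ∎

By Lemma 4.3, Claim 4.5 applies to every wedge with vertex in $\{x\ge R_1+|t|/2\}$, for $R_1$ large. Lemma 4.3 also forces $v=0$. Any two wedges overlap, so $y$ can be taken the same for all of them. Hence $\phi=h(x)$ in this region, where $h$ is a maximal solution of $h''=U'(h)$.

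Fix $(t,x)$ with $x$ in the domain of $h$. For large $X$, the functions $\phi$ and $h$ agree near the segment $\{(t',X):|t'-t|\le X-x\}$. Uniqueness for the wave equation, with $x$ as the evolution variable, gives $\phi(t,x)=h(x)$. Since $\phi$ is bounded, $h$ is global and $\phi\equiv h$. ∎

## 5. Virial type arguments

### 5.1. Counting the kinks

**Lemma 5.1.** *For every $\eta>0$, the following holds if $m$ is small enough. Around any point $(t_0,x_0)$, a solution that is non-radiating at rest is $\eta$-close to a static solution of the massless equation. The closeness is uniform on the square $|t-t_0|,|x-x_0|\le1/\eta$. For the derivatives at time $t_0$, it holds in $L^2(|x-x_0|\le1/\eta)$.*

*Proof.* Otherwise, take counterexamples with $m_n\to0$, translated to the origin. They satisfy (3.6) with a uniform constant. Lemma 3.3 and Proposition 4.1 give a contradiction. ∎

We say that a solution is *$\eta$-resolved* at a point if, on the square of radius $1/\eta$ around that point, it is uniformly within $\eta$ of a vacuum or of a travelling massless kink or antikink with $\gamma\le1+2E/M_0$.

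Suppose that $\eta$ is small and that $\phi$ is $\eta$-resolved at all points, for $t$ in some interval. Let $\Gamma(t)$ be the set of $x$ at which $\phi(t,x)$ is the midpoint of two consecutive vacua. Comparison with the local models gives the following facts.

- **(a)** $\Gamma(t)$ consists of groups of diameter $O(\eta)$, at mutual distance at least $1/(2\eta)$. We call these groups the *kinks* of $\phi$, and denote their leftmost points by $y_1(t)<\dots<y_N(t)$.
- **(b)** The distance from $\phi(t,x)$ to the set of vacua is $O\big(\eta+\langle\operatorname{dist}(x,\Gamma(t))\rangle^{-1}\big)$.
- **(c)** Each kink carries energy at least $M_0-o(1)$ as $\eta,m\to0$, and at least $M_0/2$ within a bounded distance of $y_j$. This follows from $e\ge|\phi_x|\sqrt{2W}$.
- **(d)** For $|t'-t|\le1$, the kinks at times $t$ and $t'$ correspond bijectively, with the same orientations, and $|y_j(t')-y_j(t)|\le2$. In particular, $N$ is constant. If the local models are static, the displacement is $O(\eta)$.

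By Lemma 5.1, these facts apply to non-radiating solutions at rest. The rest of this section proves the following.

**Proposition 5.2.** *For $m>0$ small enough, a solution that is non-radiating at rest and has $N\le1$ is static.*

We first treat $N=1$. After a reflection and the addition of a period, $\phi(t,\pm\infty)=z_\pm$. Unless stated otherwise, $o(1)$ denotes a quantity that tends to $0$ with $m$, uniformly in $\phi$ and $t$.

### 5.2. Decomposition of the solution

For $\pm X\ge0$, let $S=|H(X)-z_\pm|$ and define $\xi$ by $S=\sqrt2\,m/\sinh\xi$. By (A),
$$
2W(H)=S^2\big(m^2+\tfrac12S^2\big)\big(1+O(S+m^2)\big).
$$
Thus $d\xi/d|X|$ is comparable to $m$ and equals $m(1+O(S+m^2))$. Consequently $\xi$ is comparable to $m\langle X\rangle$, and
$$
\xi=m|X|\big(1+O(m^2)\big)+O\big(m\log(2+|X|)\big),\qquad S\lesssim\langle X\rangle^{-1},\qquad|H^{(k)}|\lesssim\langle X\rangle^{-1-k} \tag{5.1}
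$$
for $k=1,2,3$. For fixed $m>0$, the function $S$ and these derivatives also decay exponentially.

Set $\Lambda=\frac32H'+XH''$, and let $\Lambda_0$ be the same function for $m=0$. Then
$$
\int H'\Lambda=M_m,\qquad\int\Lambda=\tfrac12(z_+-z_-),\qquad\int\langle X\rangle^{1/2}|\Lambda-\Lambda_0|=o(1).
$$
By Lemma 5.1, fact (b) and the implicit function theorem, there is a $C^1$ function $y(t)=y_1(t)+o(1)$ such that
$$
w_1(t,X)=\phi(t,y(t)+X)-H(X),\qquad w_2(t,X)=\phi_t(t,y(t)+X)
$$
satisfy $\int w_1\Lambda=0$. Moreover, for each fixed $\rho$,
$$
\|w_1\|_{L^\infty(\mathbb R)}+\|(\partial_Xw_1,w_2)\|_{L^2(-\rho,\rho)}=o(1). \tag{5.2}
$$
The energy bound gives $\|w_1\|_{L^2}=O_m(1)$. The equations are
$$
\begin{aligned}
\partial_tw_1&=w_2+\dot y\,(H'+\partial_Xw_1),\\
\partial_tw_2&=\partial_X^2w_1-W'(H+w_1)+W'(H)+\dot y\,\partial_Xw_2 .
\end{aligned} \tag{5.3}
$$
Differentiating the orthogonality relation gives
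$$
\int w_2\Lambda=-\dot y\Big(M_m-\int w_1\Lambda'\Big)=-\dot y\,\big(M_0+o(1)\big). \tag{5.4}
$$

Fix a smooth $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. Let $T$ be large, depending on $m$ and $\phi$, and set $R=\sqrt T$. With $x=y(t)+X$, define
$$
\theta(t)=\chi(t/T),\qquad\vartheta(x)=\chi(x/R)^2,\qquad g=\chi(x/R)\,w_1,
$$
$$
K(t)=\int(\partial_Xg)^2+\int\vartheta w_1^4+\dot y^2 .
$$
We consider only $|t|\le2T$. By (3.7), $|y(t)|\le R/2$ at these times, so the tails of the kink are exponentially small wherever $\vartheta\ne1$.

We have $|g(X)-g(0)|\le|X|^{1/2}\|\partial_Xg\|_{L^2}$. The orthogonality relation and Hardy's inequality therefore give
$$
g(0)^2+\int\frac{g^2}{\langle X\rangle^2}\lesssim\int(\partial_Xg)^2+O_m(T^{-1}). \tag{5.5}
$$

### 5.3. The Virial identity

Let
$$
F(X,w)=W(H+w)-W(H)-W'(H)w,\qquad\mathcal G(X,w)=\tfrac12w\,\partial_wF-F-X\partial_XF .
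$$
Define
$$
\mathcal I=\int\phi_tf\,dx,\qquad f=\tfrac12\vartheta w_1-XH'(X).
$$
Note that $\mathcal I=O_m(1)$. We claim that
$$
\int\vartheta s=\dot{\mathcal I}+\big(M_0+o(1)\big)\dot y^2+\int\vartheta\big[(\partial_Xw_1)^2+\mathcal G(X,w_1)\big]+O_m(T^{-1}). \tag{5.6}
$$

Indeed, $\dot{\mathcal I}=\int\phi_tf_t-\phi_xf_x-W'(\phi)f$, and at fixed $x$,
$$
f_t=\tfrac12\vartheta(\phi_t+\dot yH')+\dot y\,(XH')'.
$$
We compute $\int\vartheta s-\dot{\mathcal I}$ up to exponentially small errors. The terms containing $\phi_t$ add up to $-\dot y\int w_2\Lambda$, which is given by (5.4).

Using $(H')^2=2W(H)$ and $H''=W'(H)$, the remaining terms that contain $\vartheta$ add up to
$$
\int\vartheta\big[(\partial_Xw_1)^2+\tfrac12w_1\partial_wF-F\big]-2\int H''w_1-\tfrac14\int\vartheta''w_1^2 .
$$
Since $(XH')''=2H''+XH'W''(H)$, the other terms are
$$
-\int\phi_x(XH')'-\int W'(\phi)XH'=2\int H''w_1-\int X\partial_XF .
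$$
The linear terms cancel, and $\int\vartheta''w_1^2=O_m(R^{-2})$. This proves (5.6).

### 5.4. Coercivity in the tails

**Lemma 5.3.** *There are $c,C,R_1>0$ such that, for $m$ small,*
$$
\int\vartheta\big[(\partial_Xw_1)^2+\mathcal G\big]\ge c\int\big[(\partial_Xg)^2+\vartheta w_1^4\big]-C\|w_1\|^2_{L^2(-R_1,R_1)}-O_m(T^{-1}).
$$

*Proof.* Write $w=w_1$.

**Step 1.** For $\pm X\ge R_1$, let $u=H-z_\pm$ and $\beta=-XS'/S$. Then $Xu'=-\beta u$ and $(1+\beta)S\lesssim|X|^{-1}$. For the model potential $\frac12m^2u^2+\frac14u^4$, the function $\mathcal G$ equals
$$
\mathcal G_0=w^2\Big[\tfrac14w^2+(\beta+\tfrac12)uw+3\beta u^2\Big]=w^2\Big[\big(\tfrac12w+(\beta+\tfrac12)u\big)^2+\tfrac34S^2-(\beta-1)^2S^2\Big].
$$
By (A), the difference between $W(z_\pm+u)$ and the model potential has third derivative $O\big((m^2+|u|)|u|\big)$. With (5.2), this gives
$$
|\mathcal G-\mathcal G_0|\le\epsilon\,(w^4+X^{-2}w^2),
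$$
where $\epsilon\to0$ as $R_1\to\infty$ and $m\to0$.

We have $\beta=|X|\,(d\xi/d|X|)\coth\xi$. By (5.1), and with the same meaning of $\epsilon$,
$$
(\beta-1)^2S^2\le q_m(X)+\epsilon X^{-2},\qquad q_m(X)=\frac{2m^2\,(mX\coth mX-1)^2}{\sinh^2mX}.
$$
For $0<\kappa\le1$, the term $w^2\big(\frac12w+(\beta+\frac12)u\big)^2$ is at least $\kappa\big(\frac18w^4-CX^{-2}w^2\big)$. Choosing $\epsilon$ small compared with $\kappa$, we obtain
$$
\mathcal G\ge\tfrac\kappa{16}w^4-\big(q_m+C\kappa X^{-2}\big)w^2\qquad\text{for }|X|\ge R_1. \tag{5.7}
$$

**Step 2.** We bound $q_m$ in the manner of Bargmann [Ba]. Let $k(\xi)=\sinh^{-2}\xi$, so that $k''=4k+6k^2$. Then
$$
\xi\,(\xi\coth\xi-1)^2\,k=\tfrac13\xi^3k+\big(\tfrac16\xi^3k'+\tfrac12\xi^2k\big)'.
$$
The last parenthesis tends to $\frac16$ at $0$ and to $0$ at infinity. Also $\int_0^\infty\xi^3k=\frac32\zeta(3)$. Therefore
$$
\int_0^\infty Xq_m\,dX=\zeta(3)-\tfrac13<\tfrac78,\qquad\int q_m\lesssim m .
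$$
On each half-line,
$$
g(X)^2\le(1+\kappa)\,|X|\,\|\partial_Xg\|^2+C_\kappa\, g(0)^2,
$$
where the $L^2$ norm is taken on that half-line. Using (5.5), we find
$$
\int_{|X|\ge R_1}\big(q_m+C\kappa X^{-2}\big)g^2\le\big(\tfrac78+C\kappa+C_\kappa m\big)\int(\partial_Xg)^2+O_m(T^{-1}).
$$

Fix $\kappa$ small, then $R_1$ large, and take $m$ small. We have
$$
\int\vartheta(\partial_Xw)^2=\int(\partial_Xg)^2+O_m(T^{-1}),
$$
and $\mathcal G\ge w^4-Cw^2$ for $|X|\le R_1$. The lemma now follows from (5.7). ∎

### 5.5. Control of the local term

Let $\mathcal L=-\partial_X^2+U''(H_0)$. The next lemma needs no spectral hypothesis, because for the massless kink every nonzero frequency lies in the continuous spectrum.

**Lemma 5.4.** *For every $\delta>0$ there are $\rho\geq R_1$ and $C$ such that, for all $\omega\in\mathbb R$, $b\in\mathbb C$ and $a\in H^1_{\rm loc}$ with $a'\in L^2$,*
$$
\|a\|^2_{L^2(-R_1,R_1)}\le\delta\big(\|a'\|_{L^2}^2+|b|^2\big)+C\Big|\int a\Lambda_0\Big|^2+\frac C{\langle\omega\rangle^2}\big\|(\mathcal L-\omega^2)a-i\omega bH_0'\big\|^2_{H^{-1}(-\rho,\rho)}.
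$$

*Proof.* Otherwise there are counterexamples $(a_n,b_n,\omega_n)$ for $\rho=C=n$, normalized by $\|a_n\|_{L^2(-R_1,R_1)}=1$. Then $a_n'$ is bounded in $L^2$, the $b_n$ are bounded, and $|a_n|\lesssim\langle X\rangle^{1/2}$. After extraction, $b_n\to b$ and $a_n\to a\ne0$ locally uniformly, with $a'\in L^2$ and $\int a\Lambda_0=0$.

If $|\omega_n|\to\infty$, dividing the equation by $\omega_n^2$ gives $a=0$. So we may assume that $\omega_n\to\omega$, and then
$$
(\mathcal L-\omega^2)a=i\omega bH_0'.
$$

If $\omega\ne0$, the function $a+ib\omega^{-1}H_0'$ solves the homogeneous equation and has its derivative in $L^2$. The potential $U''(H_0)=O(X^{-2})$ is integrable, so nonzero solutions are asymptotic to nonzero combinations of $e^{\pm i\omega X}$. Hence this function vanishes.

If $\omega=0$, the solutions of $\mathcal La=0$ that are not multiples of $H_0'$ grow like $|X|^3$.

In both cases $a$ is a multiple of $H_0'$. Since $\int H_0'\Lambda_0\ne0$, we get $a=0$, a contradiction. ∎

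Fix $\delta$ and the corresponding $\rho$. On $(-\rho,\rho)$ we have $g=w_1$, and (5.3) can be written
$$
\partial_t(\theta g)-\theta\dot yH_0'-\theta w_2=r_1,\qquad\partial_t(\theta w_2)+\mathcal L(\theta g)=r_2 .
$$
By (5.2) and (5.5),
$$
\|r_1\|_{H^{-1}(-\rho,\rho)}^2+\|r_2\|_{H^{-1}(-\rho,\rho)}^2\le o(1)\,\theta^2K+O_m(T^{-1})\mathbf 1_{|t|\le2T}.
$$
In the same way, the orthogonality relation gives $|\int g\Lambda_0|^2\le o(1)K+O_m(T^{-1})$.

Let $a$ and $b$ be the Fourier transforms in time of $\theta g$ and $\theta\dot y$. On $(-\rho,\rho)$ they satisfy
$$
(\mathcal L-\omega^2)a-i\omega bH_0'=\hat r_2+i\omega\hat r_1 .
$$
Lemma 5.4 and Plancherel's theorem give, for $m$ small in terms of $\delta$,
$$
\int\theta^2\|w_1\|^2_{L^2(-R_1,R_1)}\,dt\le2\delta\int\theta^2K\,dt+O_m(1). \tag{5.8}
$$

### 5.6. Proof of Proposition 5.2

Since $s=\Psi_{tt}$, (3.6) gives
$$
\Big|\iint\theta^2\vartheta s\Big|=\Big|\iint(\theta^2)''\,\vartheta\,\big(\Psi(t,x)-\Psi(0,x)\big)\Big|\lesssim RT^{-3/5}=T^{-1/10}. \tag{5.9}
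$$
Multiply (5.6) by $\theta^2$ and integrate in time. The term $\dot{\mathcal I}$ contributes $O_m(1)$. Use Lemma 5.3, then (5.8) with $\delta$ small compared with $c/C$. We obtain
$$
\int\theta^2K\,dt=O_m(1)\qquad\text{as }T\to\infty. \tag{5.10}
$$

Let $[\,\cdot\,]_T$ denote the time average with weight $\theta^2$. By the Cauchy–Schwarz inequality,
$$
\Big[\int\vartheta w_1^2\Big]_T\lesssim\big(R\,[K]_T\big)^{1/2}=O_m(T^{-1/4}).
$$
It follows that $\big[2\int\vartheta W(\phi)\big]_T\to2\int W(H)=M_m$. Since $e=s+2W$, (5.9) gives $\big[\int\vartheta e\big]_T\to M_m$.

On the other hand, (3.7) shows that $\big[\int\vartheta e\big]_T\to\mathcal E$. Hence $\mathcal E=M_m$. The Bogomolny identity
$$
\mathcal E=M_m+\tfrac12\int\phi_t^2+\big(\phi_x-\sqrt{2W(\phi)}\big)^2
$$
now gives $\phi_t=0$.

If $N=0$, then $|u|\le\eta_0$ everywhere by (b), where $u=\phi-z$ for a vacuum $z$. From (3.3) with $v=0$, (5.9) and $\|u\|_{L^2}=O_m(1)$, we get $\iint\theta^2\vartheta u^4=O_m(1)$. The same averaging argument gives $\mathcal E=0$. ∎

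## 6. End of the proof of Theorems 1.1 and 1.2

Let $\phi$ be a solution with $\mathcal E\le E$. Fix a small $\eta$, and let $m>0$ be small in terms of $E$ and $\eta$.

### 6.1. Limit profiles and asymptotic velocities

A *profile* is a locally uniform limit $\phi_\infty$ of translates $\phi(t_n+\cdot,x_n+\cdot)$ with $t_n\to+\infty$. After extraction, $x_n/t_n\to v\in[-\infty,\infty]$.

If $|v|>1$, the profile is a vacuum by finite speed of propagation. Otherwise Lemmas 3.3 and 3.4 apply. Thus a profile that is not a vacuum is non-radiating with velocity $v\in(-1,1)$, and the convergence to it is strong in local energy.

Its rest frame version $\tilde\phi$ has energy at most $E/\gamma$. By Proposition 5.2, $\tilde\phi$ has at least one kink, so $\gamma\le2E/M_0$.

Apply Lemma 5.1 to $\tilde\phi$ and boost back. By compactness, for $t$ large, $\phi$ is $\eta$-resolved at every point $(t,x)$. When the local model is a kink, its velocity can be taken within $\eta$ of $x/t$. Facts (a)–(d) then define $N$, the signs $\iota_j$ and the functions $y_j$.

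The convex functions $v\mapsto\Psi(t,vt)/t$ converge to $\Psi_*$. Hence the energy distribution in the variable $x/t$ converges weakly to the finite measure $\Psi_*''$. By (c), every limit point of $y_j(t)/t$ is an atom of this measure, of mass at least $M_0/2$. There are finitely many such atoms, and the set of limit points is connected by (d). Therefore $y_j(t)/t$ has a limit $v_j$. A profile centered at $y_j(t_n)$ is not a vacuum, so $|v_j|<1$.

Since $H_m\to H_0$ uniformly, (a) and (b) give part (i) of Theorem 1.2 when $\eta$ and $m$ are small. We may assume that $\varepsilon$ is smaller than the distance between two vacua.

### 6.2. Conclusion

Consider a profile for which at most one of the sequences $y_j(t_n)-x_n$ is bounded, while the others tend to $\pm\infty$. We show that it is a vacuum or a travelling kink.

Suppose that it is not a vacuum. By (d), each kink of $\tilde\phi$ follows a curve of speed $O(\eta)$ in the rest frame. This curve meets the line $\{t=0\}$ of the original frame, and there $\phi_\infty(0,\cdot)$ crosses a midpoint between two vacua. Different kinks give crossings at mutual distance at least $c/\eta$.

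By uniform convergence and (a), each crossing lies within $O(\eta)$ of a limit of some $y_j(t_n)-x_n$. Hence $\tilde\phi$ has at most one kink, and it has none if all the sequences are unbounded. Proposition 5.2 shows that $\tilde\phi$ is static.

If $\min_j|x_n-y_j(t_n)|\to\infty$, the profile is therefore a vacuum. The sum of kinks in the definition of $r$ also tends to a vacuum along $(t_n,x_n)$, and by (i) it is the same one. This proves (ii).

Assume now that $y_{j+1}-y_j\to\infty$ for all $j$, and take $x_n=y_j(t_n)$. The profile is a travelling kink with velocity $v_j$ and orientation $\iota_j$, and it takes the midpoint value at the origin. Up to a period, it is therefore $H_{v_j}(\iota_j(x-v_jt))$. The sequence $t_n$ is arbitrary, and the convergence is strong in local energy. Together with (ii), this proves (iii). Theorem 1.2 is proved.

For Theorem 1.1, take $E=3M_0$. By (c), we have $N(M_0-o(1))\le\mathcal E$. In case (i), $N$ is odd and $N<3$, so $N=1$. In case (ii), $N$ is even and $N<2$, so $N=0$. Both statements follow from Theorem 1.2(iii). ∎

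## References

- [Ba] V. Bargmann, On the number of bound states in a central field of force, *Proc. Nat. Acad. Sci. USA* 38 (1952).
- [CPS] D. Campbell, M. Peyrard, P. Sodano, Kink-antikink interactions in the double sine-Gordon equation, *Physica D* 19 (1986).
- [CJ] G. Chen, J. Jendrej, Kink networks for scalar fields in dimension 1+1, *Nonlinear Anal.* 215 (2022).
- [CLY] G. Chen, Y. Li, Z. Yang, Asymptotic stability of moving kinks with an internal mode, arXiv:2611.13279.
- [CLL] G. Chen, J. Liu, B. Lu, Long-time asymptotics and stability for the sine-Gordon equation, arXiv:2009.04260.
- [CL] G. Chen, J. Lührmann, Asymptotic stability of the sine-Gordon kink, arXiv:2411.07004.
- [CM] S. Cuccagna, M. Maeda, Asymptotic stability of kink with internal modes under odd perturbation, *NoDEA* 30 (2023).
- [DM] J.-M. Delort, N. Masmoudi, *Long-time dispersive estimates for perturbations of a kink solution of one-dimensional cubic wave equations*, EMS Press, 2022.
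- [De] J. Dereziński, Asymptotic completeness of long-range $N$-body quantum systems, *Ann. of Math.* 138 (1993).
- [DKM] T. Duyckaerts, C. Kenig, F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, *Camb. J. Math.* 1 (2013).
- [JKL] J. Jendrej, M. Kowalczyk, A. Lawrie, Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line, *Duke Math. J.* 171 (2022).
- [JL] J. Jendrej, A. Lawrie, Classification of kink clusters for scalar fields in dimension 1+1, arXiv:2412.16274.
- [KK] A. Komech, E. Kopylova, Attractors of Hamilton nonlinear partial differential equations, arXiv:1907.06998.
- [KM] M. Kowalczyk, Y. Martel, Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode, arXiv:2203.04143.
- [KMM] M. Kowalczyk, Y. Martel, C. Muñoz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, *J. Amer. Math. Soc.* 30 (2017).
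- [KMMV] M. Kowalczyk, Y. Martel, C. Muñoz, H. Van Den Bosch, A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models, *Ann. PDE* 7 (2021).
- [MM] Y. Martel, F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, *Arch. Ration. Mech. Anal.* 157 (2001).
- [MZ] F. Merle, H. Zaag, Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation, *Comm. Math. Phys.* 282 (2008).
- [We] A. Weinstein, Periodic nonlinear waves on a half-line, *Comm. Math. Phys.* 99 (1985).
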